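# A quasi-polynomial-time approximation scheme for profile maximum likelihood

Claude

*Autonomous unpublished manuscript*

**Abstract.** The profile (or pattern) maximum likelihood distribution of a sample maximizes the probability of the observed multiset of frequencies. For samples of size $n$, the best known worst-case guarantee for computing it efficiently is a factor $\exp(-O(\sqrt n\log n))$. We give a deterministic algorithm that achieves a factor $1-\varepsilon$ in time $\exp(\operatorname{polylog}(n/\varepsilon))$. In polynomial time we achieve $\exp(-O(n^{1/3}\log^{4/3}n))$, and we show that $1/3$ is the exact worst-case exponent of the Bethe approximation. The main new tool is a correlation decay theorem for permanents of totally positive band matrices, whose correlation length is polylogarithmic in the size of the matrix.

## 1. Introduction

Suppose a sample of size $n\ge2$ contains $m$ distinct symbols, with multiplicities $\mu_1,\dots,\mu_m$. Under a distribution $p$, the pattern of the sample has probability
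$$P(p)=\sum_{\sigma}\prod_{j=1}^m p_{\sigma(j)}^{\mu_j},$$
where $\sigma$ ranges over injections from $[m]$ into the alphabet. The probability of the profile is a fixed multiple of $P(p)$.

For $k\ge m$, let $\mathrm{OPT}_k$ be the maximum of $P$ over distributions on $k$ symbols. Let $\mathrm{OPT}_\infty$ be the supremum over all discrete distributions. A distribution on at most $k$ symbols is a *$\beta$-approximate PML distribution* if $P(p)\ge\beta\,\mathrm{OPT}_k$. As usual, running time is measured in terms of $n$.

### Previous results

PML was introduced by Orlitsky, Santhanam, Viswanathan and Zhang [1]. Acharya, Das, Orlitsky and Suresh [2] showed that it yields sample-optimal estimators for several symmetric properties, and asked for efficient approximation algorithms. The known polynomial-time guarantees are as follows.

| Authors | Factor $\beta$ |
|---|---|
| Charikar, Shiragur, Sidford [3] | $\exp(-\tilde O(n^{2/3}))$ |
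| Anari, Charikar, Shiragur, Sidford [4] | $\exp(-O(\sqrt n\log n))$ |
| Anari, Charikar, Shiragur, Sidford [5] | $\exp(-O(f\log n))$ |

Here $f$ is the number of distinct multiplicities, which can be of order $\sqrt n$. Charikar, Jiang, Shiragur and Sidford [6] reached the exponent $1/3$ for a weaker notion of approximation, which compares only with distributions on a fixed grid.

Vontobel [7] proposed replacing the permanent that underlies $P$ by the Bethe permanent. By [4], this loses at most a factor $\exp(O(\sqrt n\log n))$.

Algorithms for the permanent, such as [8] and the recent deterministic ones [9, 10], approximate $P(p)$ for a given $p$. They do not address the nonconvex maximization over $p$.

### New results

In the first two theorems, $k\ge m$ is part of the input and may be $\infty$.

**Theorem 1.** Given $\varepsilon\in(0,1)$, a deterministic algorithm computes a $(1-\varepsilon)$-approximate PML distribution, and the value $\mathrm{OPT}_k$ to relative error $\varepsilon$, in time $\exp(O(\log^{28}(n/\varepsilon)))$.

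In particular, approximating PML within $1-1/\mathrm{poly}(n)$ is not NP-hard unless NP has quasi-polynomial-time algorithms.

**Theorem 2.** A deterministic polynomial-time algorithm computes an $\exp(-O(n^{1/3}\log^{4/3}n))$-approximate PML distribution.

Let $\mathrm{OPT}^B_k\le \mathrm{OPT}_k$ be the optimum of the Bethe approximation, defined in Section 3.

**Theorem 3.** For $m\le k\le n^2$ and for $k=\infty$,
$$\mathrm{OPT}^B_k\ge \exp(-O(n^{1/3}\log^{4/3}n))\,\mathrm{OPT}_k.$$
There are arbitrarily large instances, with $k=m$, for which $\mathrm{OPT}^B_k\le\exp(-\Omega(n^{1/3}))\,\mathrm{OPT}_k$.

We have not optimized the exponent 28. We do not obtain a fully polynomial scheme, and the complexity of exact PML remains open.

### Method

We build on the analysis of the uniform distribution by Chan, Fernandes, Kashyap and Krishnapur [11]. They perturb the uniform distribution and express the derivatives of the permanent as moments of a random matching. They find a local maximum when $k<(n^2-n)/(\sum_j\mu_j^2-n)$, and a local minimum when $k$ exceeds this threshold. We carry two features of their calculation to all orders.

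First, their condition says that the multiplicity matched to a symbol has smaller variance than a binomial. At a global optimum, the same kind of perturbation bounds the entire moment generating function (Section 2). This gives Theorem 2, and it lets us replace the matrix by a band matrix.

Second, their expansion depends on the data only through power sums. This remains true at higher orders, so any number of nearly equal probabilities can be described by polylogarithmically many bits (Section 5).

The remaining difficulty is to show that distant parts of the band barely interact. We prove this in Section 4, and obtain Theorem 1 by dynamic programming in Section 6.

## 2. Perturbing the optimum

We first reduce the alphabet size. Map the alphabet of any distribution to $[k]$ by a uniformly random function. A sample with $m$ distinct symbols keeps its pattern with probability at least $1-\binom m2/k$. Hence
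$$\mathrm{OPT}_k\ge\Big(1-\frac{n^2}{2k}\Big)\mathrm{OPT}_\infty. \tag{1}$$

Now let $k$ be finite, put $\mu_j=0$ for $m<j\le k$, and set $0^0=1$. For $\lambda\in[0,\infty)^k$ define
$$F(\lambda)=\operatorname{per}\big(e^{-\lambda_i}\lambda_i^{\mu_j}\big)_{i,j\le k}.$$
For a distribution $p$ and $s>0$ we have $F(sp)=(k-m)!\,e^{-s}s^nP(p)$. So $F$ attains its maximum $F^*>0$ at $\lambda^*=np^*$, where $p^*$ is a PML distribution. Moreover,
$$\frac{P(\lambda/\|\lambda\|_1)}{\mathrm{OPT}_k}\ge\frac{F(\lambda)}{F^*}. \tag{2}$$
It therefore suffices to maximize $F$ approximately.

Draw a permutation $\sigma$ with probability proportional to $\prod_i(\lambda_i^*)^{\mu_{\sigma(i)}}$, and put $X_i=\mu_{\sigma(i)}$.

**Lemma 4.** For every $i$ and every $s>0$,
$$\Pr\big(|\sqrt{X_i}-\sqrt{\lambda_i^*}|\ge s\big)\le2e^{-s^2}. \tag{3}$$
For every $\lambda\in(0,\infty)^k$,
$$\ln\frac{F^*}{F(\lambda)}\le\sum_i\Big(\lambda_i-\lambda_i^*-\lambda_i^*\ln\frac{\lambda_i}{\lambda_i^*}\Big), \tag{4}$$
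where the logarithmic term is zero if $\lambda_i^*=0$.

*Proof.* Multiplying $\lambda_i^*$ by $e^t$ cannot increase $F$. This says exactly that
$$\mathbb E e^{tX_i}\le\exp\big(\lambda_i^*(e^t-1)\big)\qquad(t\in\mathbb R).$$
Equality holds at $t=0$, so $\mathbb EX_i=\lambda_i^*$.

If $\lambda_i^*=0$, then $X_i=0$ and (3) is trivial. Otherwise, for $x>0$, apply Markov's inequality with $e^t=\sqrt{x/\lambda_i^*}$. Since $t\ge1-e^{-t}$, the tail of $X_i$ beyond $x$, on either side of the mean, has probability at most
$$\exp\big(\lambda_i^*(e^t-1)-tx\big)\le\exp\big(-(\sqrt x-\sqrt{\lambda_i^*})^2\big).$$
The case $x=0$ follows by taking a limit. This proves (3).

Finally,
$$\frac{F(\lambda)}{F^*}\ge e^{-\sum_i(\lambda_i-\lambda_i^*)}\;\mathbb E\prod_{i:\lambda_i^*>0}(\lambda_i/\lambda_i^*)^{X_i}.$$
Jensen's inequality, used as in the EM algorithm, gives (4). ∎

## 3. Polynomial time and the Bethe approximation

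The Bethe permanent of a nonnegative matrix $A$ is
$$\operatorname{per}_B(A)=\max_Q\ \exp\sum_{i,j}\Big[Q_{ij}\ln\frac{A_{ij}}{Q_{ij}}+(1-Q_{ij})\ln(1-Q_{ij})\Big],$$
where $Q$ ranges over doubly stochastic matrices. Gurvits [12] proved that $\operatorname{per}_B(A)\le\operatorname{per}(A)$.

Define $F_B$ like $F$, with $\operatorname{per}_B$ in place of $\operatorname{per}$. Put
$$\mathrm{OPT}_k^B=\max_p\frac{\operatorname{per}_B(p_i^{\mu_j})}{(k-m)!},\qquad \mathrm{OPT}_\infty^B=\sup_k\mathrm{OPT}_k^B.$$
The two permanents behave identically under row and column scaling, so $\mathrm{OPT}_k^B/\mathrm{OPT}_k=\max F_B/F^*$.

### Proof of Theorem 2 and the first part of Theorem 3

By (1) we may assume $k\le n^2$. Both claims follow if we find, in polynomial time, a vector $\lambda$ with
$$F_B(\lambda)\ge \exp(-O(n^{1/3}\log^{4/3}n))\,F^*.$$

**Discretization.** Choose a rational $\delta\le1$ of order $n^{-1/3}\log^{2/3}n$. Let $\rho_a=(1+\delta)^{a-1}/k$ for $1\le a\le r$, where $r$ is the first index with $\rho_r\ge n$. Then $r=O(\delta^{-1}\log n)$.

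Round each $\lambda_i^*$ up to this grid, obtaining $\hat\lambda$. The $i$th term of (4) is at most $\lambda_i^*\delta^2/2$ if $\lambda_i^*\ge1/k$, and at most $1/k$ otherwise. Thus
$$F(\hat\lambda)\ge e^{-1-n\delta^2/2}F^*. \tag{5}$$

**Relaxation.** For a probability vector $g$ on $[r]$, define
$$\ell_j(g)=\sum_a g_ae^{-\rho_a}\rho_a^{\mu_j},\qquad \mathcal L(g)=\prod_{j=1}^k\ell_j(g).$$
This mixture likelihood is a known relaxation of PML; see [13, Appendix D] and compare [3, 4].

If the coordinates of $\lambda$ are drawn independently from the grid according to $g$, then $\mathbb EF(\lambda)=k!\,\mathcal L(g)$. Take $g$ to be the empirical distribution of $\hat\lambda$. By the method of types, $\lambda$ is then a rearrangement of $\hat\lambda$ with probability at least $(k+1)^{-r}$. Hence
$$k!\max_g\mathcal L(g)\ge(k+1)^{-r}F(\hat\lambda). \tag{6}$$

Requiring $g_a\ge1/(2kr)$ for all $a$ loses at most a factor 2, by mixing with the uniform vector. On that domain $\ln\mathcal L$ is concave with polynomially bounded gradient. So in polynomial time we find a positive $g$ that maximizes $\mathcal L$ within a constant factor. All arithmetic can be made rational by approximating each $e^{-\rho_a}$ within a factor $1+1/k$, which costs another constant factor.

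**Rounding.** Let $\beta_{aj}=g_ae^{-\rho_a}\rho_a^{\mu_j}/\ell_j(g)$. Each column of $\beta$ sums to 1. We modify $\beta$ to a matrix $\beta'$ that also has integer row sums.

Put $A_j=\{a:\beta_{aj}\ge1/(2kr)\}$. This set carries mass at least $1-1/(2k)$ in column $j$. Start with the empty forest on $[r]$ and scan the columns once.

- If $A_j$ lies in one component, let column $j$ of $\beta'$ be column $j$ of $\beta$ conditioned on $A_j$.
- Otherwise, add an edge between two elements of $A_j$ in different components. Column $j$ of $\beta'$ will be supported on the two ends of this edge.

Root each tree and work up from the leaves. Give each non-root vertex the share of its parent edge's column that makes its row sum an integer, and give the rest to its parent. Every column lies within one tree, so the roots also have integer row sums.

Fewer than $r$ columns correspond to edges. Therefore
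$$\mathcal D:=\sum_{a,j}\beta'_{aj}\ln\frac{\beta'_{aj}}{\beta_{aj}}\le1+r\ln(2kr).$$

Let $\lambda$ contain $k_a=\sum_j\beta'_{aj}$ copies of $\rho_a$. When $\lambda_i=\rho_a$, put $Q_{ij}=\beta'_{aj}/k_a$. This matrix is doubly stochastic. Using $(1-x)\ln(1-x)\ge-x$ and then the log-sum inequality,
$$\ln F_B(\lambda)\ge\ln\mathcal L(g)-\mathcal D+\sum_ak_a\ln\frac{k_a}{g_a}-k\ge\ln\mathcal L(g)-\mathcal D+k\ln k-k.$$
By (5), (6) and Stirling's formula, this is at least $\ln F^*-O(n\delta^2+r\log n)$. Our choice of $\delta$ gives the claim. ∎

### Proof of the second part of Theorem 3

Fix a large integer $C$. Take each multiplicity $(Ct)^2$, for $1\le t\le T$, twice, and let $k=m=2T$. Then $n=\Theta(T^3)$.

Divide column $j$ of the matrix defining $F$ by $e^{-\mu_j}\mu_j^{\mu_j}$. Since $\ln x\le2(\sqrt x-1)$, the resulting matrix satisfies
$$A_{ij}\le\exp\big(-(\sqrt{\lambda_i}-\sqrt{\mu_j})^2\big).$$
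At $\lambda=\mu$ we have $\operatorname{per}A\ge2^T$.

For any $\lambda$, each row has two entries that are at most 1, and its other entries sum to at most $\xi$, where $\xi\to0$ as $C\to\infty$. Suppose $Q$ puts masses $x,y$ on those two entries and mass $z=1-x-y$ elsewhere in the row. The row contributes at most
$$\varphi(x)+\varphi(y)+z\ln(\xi/z),\qquad \varphi(x)=-x\ln x+(1-x)\ln(1-x),$$
to the exponent in $\operatorname{per}_B A$.

The function $\varphi$ is continuous and $\varphi(x)+\varphi(1-x)=0$. So the maximum of this bound tends to 0 as $\xi\to0$. Choose $C$ to make it at most $\frac14\ln2$. Then $\operatorname{per}_BA\le2^{T/2}$ for every $\lambda$, and $\max F_B\le2^{-T/2}F^*$. ∎

## 4. Decay of correlations

A *$K$-band graph* is a finite bipartite graph, with sides called rows and columns, and weights $w_{uv}=w_{vu}\ge0$. Each side is totally ordered. Each vertex has an integer *cell* $c(u)$, which is nondecreasing along each side. We require three properties.

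- **(B)** If $|c(u)-c(v)|>1$, then $w_{uv}=0$.
- **(T)** If $u<u'$ on one side and $v<v'$ on the other, then $w_{uv}w_{u'v'}\ge w_{uv'}w_{u'v}$.
- **(H)** On each side, each cell is partitioned into at most $K$ intervals, called *hubs*. If $u,u'$ lie in one hub, then $w_{uv'}w_{u'v}\ge\frac12w_{uv}w_{u'v'}$ for all $v,v'$ on the other side.

These properties survive the deletion of vertices. A hub may contain any number of vertices.

For a graph with at most $N$ vertices, put
$$R=\lceil\log_2N\rceil+1,\qquad \ell=5R+1,\qquad h=2K\ell,\qquad\gamma=\frac1{2100h^7}.$$

**Theorem 5.** Consider a $K$-band graph with at most $N$ vertices and two more rows than columns. Let $a,a',b,b'$ be distinct rows. Suppose that, for integers $s$ and $\tau\ge0$,
$$c(a),c(a')\le s,\qquad c(b),c(b')>s+\tau\ell.$$
Let $Z_{xy}$ be the permanent obtained by keeping $x,y$ and deleting the other two of these four rows. Then
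$$|Z_{ab}Z_{a'b'}-Z_{ab'}Z_{a'b}|\le(1-\gamma)^\tau\,(Z_{ab}Z_{a'b'}+Z_{ab'}Z_{a'b}).$$

We write the difference as a signed sum over pairs of paths. Pairs that visit a common hub partly cancel, in the spirit of the Lindström–Gessel–Viennot lemma. Property (T) forces such visits, or an early closing of the path, to occur often.

### 4.1 Configurations

Fix $b,b'$. An *instance* is an induced subgraph containing $b,b'$, together with two further distinct vertices $a,a'$, called its *sources*. In a general instance each source may be a row or a column.

A *configuration* is a multigraph in which $a,a',b,b'$ have degree 1 and all other vertices of the instance have degree 2. It consists of two paths, some doubled edges, and some cycles of length at least 4. Its weight is the product of its edge weights, times 2 for each cycle of length at least 4. We consider only configurations of positive weight.

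Let $W_+$, $W_-$ and $W_0$ be the total weights of the configurations in which $a$ is joined to $b$, $b'$ and $a'$, respectively. Put
$$W=W_++W_-+W_0,\qquad\Delta=W_+-W_-.$$
Exchanging the sources preserves $W$ and negates $\Delta$.

In the setting of Theorem 5, superimpose two perfect matchings. A path between two rows has even length, so its end edges belong to different matchings. Each cycle of length at least 4 can be split between the matchings in two ways. Hence
$$Z_{ab}Z_{a'b'}=W_0+W_-,\qquad Z_{ab'}Z_{a'b}=W_0+W_+.$$
It therefore suffices to prove
$$|\Delta|\le(1-\gamma)^\tau W. \tag{7}$$

### 4.2 The paths often meet

Consider an instance with $W>0$. Suppose its sources lie in cells at most $s$, and $b,b'$ lie in cells greater than $t:=s+\ell$. Draw a configuration with probability proportional to its weight.

Let $\pi$ be the path from $a$, stopped at its first vertex in cell $t$. If the path never reaches that cell, it ends at $a'$, and $\pi$ is the whole path. Define $\pi'$ from $a'$ in the same way.

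Call a hub *inner* if its cell lies strictly between $s$ and $t$. There are at most $h$ inner hubs. Let $\mathcal C$ be the event that $\pi$ and $\pi'$ share a vertex. For an inner hub $V$, let $\mathcal H_V$ be the event that both paths visit $V$.

**Lemma 6.** One of the events $\mathcal C$, $\mathcal H_V$ has probability at least $1/(1400h^7)$.

*Proof.* Let $\mathcal G$ be the union of these events, and call a configuration outside $\mathcal G$ *bad*. In a bad configuration, $\pi$ and $\pi'$ are disjoint, both reach cell $t$, and they share no inner hub.

**Step 1: finding crossings.** Fix a bad configuration. We claim that for each $g\in[R]$ there are steps $u_g\to v_g$ of $\pi$ and $u'_g\to v'_g$ of $\pi'$ such that:

1. $u_g<v'_g$ on one side, and $u'_g<v_g$ on the other side;
2. all four vertices lie in cells $s+5g-4,\dots,s+5g$;
3. neither path passes beyond cell $s+5g$ before taking its step.

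Put $q=s+5g-1$. Let $i^+$ be the first row on $\pi$ with cell at least $q$, and let $i\to j\to i^+$ be the two steps leading to it. Then
$$c(i)\in\{q-2,q-1\},\qquad c(j)\in\{q-1,q\},\qquad c(i^+)\in\{q,q+1\}.$$
In particular, $i<i^+$.

Call the rows before $i$ and the columns before $j$ *left*. Call the rows after $i$ and the columns after $j$ *right*. Left vertices have cell at most $q$, and right vertices have cell at least $q-2$. So $\pi'$ starts left and ends right, and it avoids $i$ and $j$. Let $u'_g\to v'_g$ be its first step from left to right.

If $u'_g$ is a column, take $(u_g,v_g)=(i,j)$. If $u'_g$ is a row, take $(u_g,v_g)=(j,i^+)$. In both cases properties 1–3 hold. By properties 2 and 3, the chosen steps occur on each path in increasing order of $g$.

**Step 2: choosing a crossing.** The *type* of an edge is the pair of hubs containing its ends. Let $\#(UV)$ be the number of edges of type $UV$ in the configuration, counted with multiplicity. At least $\#(UV)/2$ of them are distinct.

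Let $\kappa_g$ be the smaller of the type counts of $u_gv_g$ and $u'_gv'_g$. Since $1\le\kappa_g\le N$, there is a $g<R$ with $\kappa_{g+1}\le2\kappa_g$. Take the first such $g$.

Write $u,v,u',v'$ for its four vertices and $U,V,U',V'$ for their hubs. The hubs are distinct because the configuration is bad. They are intervals, so $U<V'$ and $U'<V$ elementwise. By (T),
$$w_{xx'}w_{yy'}\ge w_{xy}w_{x'y'}\qquad(x\in U,\ y\in V,\ x'\in U',\ y'\in V'). \tag{8}$$

Put $r=\max\{\#(UU'),\#(VV')\}$ and $M=16h^2$. We divide the bad configurations into three cases.

**Case A: $r=0$.** Replace the edges $uv,u'v'$ by $uu',vv'$. The result lies in $\mathcal C$. No cycle is destroyed, so by (8) the weight does not decrease.

The new edges are the only edges of their types. Hence the result and the four hubs determine the original configuration, and
$$\Pr(\text{Case A})\le h^4\Pr(\mathcal G).$$

**Case B: $1\le r\le\kappa_g/M$.** Fix four distinct inner hubs satisfying (8). On the space of all configurations, define
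$$Y=\frac{\#(UV)\,\#(U'V')}{(\#(UU')+1)(\#(VV')+1)}.$$
We claim that $\mathbb EY\le16$.

A configuration has at least $\#(UV)\#(U'V')/4$ distinct choices of an edge $xy$ of type $UV$ and an edge $x'y'$ of type $U'V'$. Replace the chosen edges by $xx',yy'$. At most two cycles are destroyed, so the weight drops by a factor of at most 4.

The denominator of $Y$ equals the product $\#(UU')\#(VV')$ in the resulting configuration. That product also bounds the number of ways in which the result can arise. Summing over all replacements proves the claim.

In Case B, the four hubs chosen in Step 2 give $Y\ge M^2r^2/(r+1)^2\ge M^2/4$. Markov's inequality and a union bound give
$$\Pr(\text{Case B})\le64h^4/M^2=1/4.$$

**Case C: $r>\kappa_g/M$.** One of the two steps with index $g+1$, call it $f$, has type count $\kappa_{g+1}<2Mr$. Suppose $f$ lies on $\pi$. The other possibility is symmetric.

One of the types $UU'$, $VV'$ has count $r$. Write it as $XX'$, where $\pi$ visits $X$ before $f$ and $\pi'$ visits $X'$. By property 2, neither end of $f$ lies in $X$. Let $x$ be the last vertex of $\pi$ in $X$ before $f$, and let $x\to y$ be the next step.

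Choose any edge $zz'$ of the configuration with $z\in X$ and $z'\in X'$. There are at least $r/2$ distinct choices. Neither $z$ nor $z'$ lies on $\pi\cup\pi'$. Indeed, it would be an interior vertex of that path, so the path would contain $zz'$ and visit both hubs.

Replace $xy,zz'$ by $xz',zy$. This has three effects.

- The path from $a$ now enters $X'$ before cell $t$, and $\pi'$ is unchanged. So the result lies in $\mathcal H_{X'}$.
- At most one cycle is destroyed. By (H), the weight drops by a factor of at most 4.
- Every type count is unchanged.

Record which path contains $f$, the hubs $X,X'$, and the hubs of the tail and head of $f$. There are at most $2h^4$ such records.

Given the record and the resulting configuration, there are fewer than $2Mr$ possibilities for $f$. Each determines the replacement. The edge $xz'$ is the first step into $X'$ of the path from $a$. The edge $yz$ is the first step into $X$ when one walks backwards from $f$.

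So, for each record, the original configurations have total probability at most
$$4\cdot\frac{2Mr}{r/2}\,\Pr(\mathcal G)=16M\Pr(\mathcal G).$$
Here we used that $r$ is determined by the record and the result. Therefore $\Pr(\text{Case C})\le512h^6\Pr(\mathcal G)$.

Adding the three cases gives
$$\tfrac34\le(1+h^4+512h^6)\Pr(\mathcal G).$$
Thus $\Pr(\mathcal G)\ge1/(700h^6)$. Since $\mathcal G$ is a union of at most $2h$ events, the lemma follows. ∎

### 4.3 Proof of Theorem 5

Let $\theta(s)\le1$ be the least nonnegative constant such that $|\Delta|\le\theta(s)W$ for every instance with sources in cells at most $s$. We show that
$$\theta(s)\le(1-\gamma)\,\theta(t)\qquad\text{whenever }t=s+\ell<\min\{c(b),c(b')\}. \tag{9}$$
Iterating (9) proves (7).

Fix an instance with $W>0$. Let $V$ be an inner hub or the empty set. Stop the path from each source when it first reaches $V$, cell $t$, or the other source. If the two stopped paths share a vertex, the sources are joined, and the configuration contributes nothing to $\Delta$.

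Group the other configurations according to their disjoint stopped paths $S,S'$, with endpoints $v,v'$. Deleting all vertices of $S,S'$ except $v,v'$ leaves an instance with sources $v,v'$. Its configurations correspond bijectively to those in the group. If its totals are $W'$ and $\Delta'$, the group contributes
$$w(S)w(S')W'\ \text{ to }W,\qquad w(S)w(S')\Delta'\ \text{ to }\Delta.$$
Moreover, $|\Delta'|\le\theta(t)W'$. Taking $V=\emptyset$ gives
$$|\Delta|\le\theta(t)\,W\,(1-\Pr(\mathcal C)). \tag{10}$$

Now let $V$ be an inner hub. When $v,v'\in V$, exchange the last vertices of $S$ and $S'$. This is a fixed-point-free involution on such groups. It preserves $W'$ and negates $\Delta'$.

By (H), the two values $\alpha,\alpha'$ of $w(S)w(S')$ in a pair are within a factor 2. So $|\alpha-\alpha'|\le(\alpha+\alpha')/3$. On $\mathcal H_V$, the stopped paths either share a vertex or belong to one of these paired groups. Hence
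$$|\Delta|\le\theta(t)\,W\,\big(1-\tfrac23\Pr(\mathcal H_V)\big). \tag{11}$$
Lemma 6, (10) and (11) give (9). ∎

## 5. Permanents and power sums

We use Barvinok's zero-free theorem [14, Theorem 1.3]: *a complex square matrix whose entries all lie within $0.195$ of $1$ has nonzero permanent.* We also use his method of truncating the Taylor series of the logarithm.

**Lemma 7.** Let $I,J$ be real intervals with $|I||J|\le1/4$. Let $x\in I^N$, $y\in J^N$ and $d\ge1$. There is a number $E_d(x,y)$ with
$$\big|\ln\operatorname{per}(e^{x_iy_j})-E_d(x,y)\big|\le N2^{-d-2}$$
that depends only on $I,J$ and the power sums of $x$ and $y$ of orders $0,\dots,d$. It can be computed in $(2N)^{O(d)}$ arithmetic operations.

*Proof.* Let $x_0,y_0$ be the midpoints of $I,J$. Put $\tilde x_i=x_i-x_0$ and $\tilde y_j=y_j-y_0$. Then
$$\ln\operatorname{per}(e^{x_iy_j})=y_0\sum_ix_i+x_0\sum_jy_j-Nx_0y_0+\ln N!+G(1),$$
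where
$$G(z)=\ln\big(\operatorname{per}(e^{z\tilde x_i\tilde y_j})/N!\big).$$

For $|z|\le2$ we have $|z\tilde x_i\tilde y_j|\le1/8$, and $e^{1/8}-1<0.195$. So $G$ is analytic on a neighbourhood of this disc, with $G(0)=0$ and $\operatorname{Re}G\le N/8$ on the disc. Carathéodory's inequality bounds its $l$th Taylor coefficient in absolute value by $(N/4)2^{-l}$. Define $E_d$ by truncating the series for $G(1)$ after degree $d$. The error is at most $N2^{-d-2}$.

The first $d$ coefficients of $G$ are obtained from those of the permanent by a triangular recurrence. The coefficient of $z^l$ in the permanent is
$$\frac1{l!}\sum_\sigma\Big(\sum_i\tilde x_i\tilde y_{\sigma(i)}\Big)^l.$$
This polynomial is symmetric, and of degree at most $l$, in each of $x$ and $y$. It is therefore determined by their power sums up to order $l$. Expanding the power evaluates it as a sum of at most $N^{2l}$ explicit terms. ∎

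## 6. The approximation scheme

We prove Theorem 1 with a loss of $10\varepsilon$, assuming $\varepsilon<1/10$. Rescaling $\varepsilon$ then gives the theorem. Put
$$\nu=\lceil n^2/\varepsilon\rceil,\quad\Lambda=\ln\nu,\quad\eta=\nu^{-2},\quad L=\lceil\sqrt{2\Lambda}\rceil+1,\quad d=\lceil4\log_2\nu\rceil.$$
By (1), we may assume $k\le\nu$ at the cost of a factor $1-\varepsilon/2$.

### 6.1 Reduction to a band

The *grid* consists of the numbers $\eta(1+\eta)^t$ with integer *index* $t\ge0$. For $z\in[0,n]$, let $z^+$ be the least grid point that is at least $z$. Then $z^+\le(1+\eta)z+\eta\le z+1$, so $\sqrt{z^+}-\sqrt z\le1$.

Define
$$c(z)=\lfloor\sqrt z/L\rfloor,\qquad w(z,\mu)=z^\mu\,\mathbf 1\big[|c(z)-c(\mu)|\le1\big].$$
Let $\Omega_i$ be the set of grid points $z$ with $|c(z)-c(\mu_i)|\le1$. It contains $\mu_i^+$, and its indices are at most $\nu^{O(1)}$. On $\Omega=\prod_i\Omega_i$ define
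$$Z(\lambda)=\operatorname{per}\big(w(\lambda_i,\mu_j)\big),\qquad\Phi(\lambda)=\ln Z(\lambda)-\sum_i\lambda_i.$$
The identity permutation shows that $Z>0$ on $\Omega$. Since the band only removes terms, $\Phi\le\ln F$.

**Lemma 8.** $\max_\Omega e^{\Phi}\ge(1-2\varepsilon)e^{-2\varepsilon}F^*$.

*Proof.* By (3), with probability at least $1-2k\nu^{-2}\ge1-2\varepsilon$, every $i$ satisfies $|\sqrt{X_i}-\sqrt{\lambda_i^*}|\le L-1$.

Put $\hat\lambda_i=(\lambda_i^*)^+$. Every permutation in this event satisfies $|c(\hat\lambda_i)-c(\mu_{\sigma(i)})|\le1$ for all $i$. Rounding up does not decrease its monomial. Also,
$$\sum_i(\hat\lambda_i-\lambda_i^*)\le\eta(n+k)\le2\varepsilon.$$
Finally, reorder $\hat\lambda$ so that one permutation in the event becomes the identity. Then $\hat\lambda\in\Omega$, and the bound follows. ∎

Call the union of cells $c-1,c,c+1$ *window $c$*. Its length $J_c$ is at most $6(c+1)L^2$. Let $I_c$ be the length, on the logarithmic scale, of its part above $\eta$. Then $I_c\le6/(c-1)$ for $c\ge2$, and $I_c\le\ln(9L^2/\eta)$ for $c\le1$. So we can choose an integer $K=O(\Lambda^2)$ with $K\ge4I_cJ_c$ for all $c$.

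In each cell, divide the range of grid indices into $K$ equal intervals. These define the *row hubs*. Divide the range of integers in each cell into $K$ equal intervals to define the *column hubs*. For a hub in cell $c$, we then have
$$(\text{log-length of a row hub})\cdot J_c\le\tfrac14,\qquad(\text{length of a column hub})\cdot I_c\le\tfrac14. \tag{12}$$

Any list of grid points as rows, with the $\mu_j$ as columns, now forms a $K$-band graph when ordered by value:

- Property (B) holds by definition.
- For (T), let $z\le z'$ and $\mu\le\mu'$. If $(z,\mu')$ and $(z',\mu)$ are in the band, then so are $(z,\mu)$ and $(z',\mu')$. Also, $(z'/z)^{\mu'-\mu}\ge1$.
- For (H), if the right side is nonzero, then all four pairs are in the band. By (12), the ratio of the two products is at least $e^{-1/4}>1/2$.

The *signature* of a list of integers is its vector of power sums of orders $0,\dots,d$. Lists of at most $k$ grid indices, or at most $k$ multiplicities, have
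$$\nu^{O(d^2)}=\exp(O(\Lambda^3))$$
possible signatures. The logarithm of a grid point is an affine function of its index. So the signature of the indices determines the power sums of the logarithms.

### 6.2 Evaluating the objective

**Lemma 9.** For $\lambda\in\Omega$, one can compute $\Phi(\lambda)$ within $\nu^{-3}$ in time $\exp(O(\Lambda^5))$.

*Proof.* Group the rows by hub. Then
$$Z(\lambda)=\sum_{(S_H)}\prod_H\operatorname{per}w[H,S_H].$$
The sum is over partitions of the columns such that $|S_H|=|H|$ and $S_H$ lies in the window of $H$. Each factor has entries $e^{\mu_j\ln\lambda_i}$, so Lemma 7 applies by (12).

Replace each factor by $e^{E_d}$. This changes $\ln Z$ by at most $k2^{-d-2}\le\nu^{-3}/4$. Each factor now depends on $S_H$ only through the signature of its multiplicities.

Compute the new sum by scanning the columns in increasing order. A column can be assigned to at most $3K$ hubs. The state consists of the current signatures of these hubs. For each state, store its total weight and one representative assignment.

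When the scan leaves the window of a hub, discard the states in which that hub has the wrong number of columns. Multiply the remaining weights by its factor, and sum out its signature.

There are $\exp(O(K\Lambda^3))=\exp(O(\Lambda^5))$ states. All weights are nonnegative, so computing each factor to relative error $\nu^{-5}$ suffices. ∎

### 6.3 A small set of candidates

Let $B_c=\{i:c(\mu_i)=c\}$ for $0\le c\le T:=c(n)$. An assignment $(\lambda_i)_{i\in B_c}\in\prod_{i\in B_c}\Omega_i$ takes its values in at most $3K$ row hubs. Its *description* lists, for each of these hubs, the signature of the indices that fall in it. There are $\exp(O(\Lambda^5))$ descriptions.

For each attainable description, keep one assignment that minimizes $\sum_{i\in B_c}\lambda_i$. Call the resulting set $\mathcal N_c$, and put $\mathcal N=\prod_c\mathcal N_c\subseteq\Omega$.

Descriptions and costs are additive. So $\mathcal N_c$ can be built in time $\exp(O(\Lambda^5))$, by adding one coordinate at a time and keeping one cheapest assignment per description. Moment-matching covers of this kind appear in Daskalakis and Papadimitriou [15].

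**Lemma 10.** $\max_{\mathcal N}\Phi\ge\max_\Omega\Phi-\varepsilon$.

*Proof.* Start from a maximizer. Replace its assignment on each $B_c$ by the representative with the same description. This does not increase $\sum_i\lambda_i$.

Since $Z$ is symmetric in its arguments, we can compare its values by making the replacement one hub at a time. Suppose a step changes a set $H$ of rows. Expand the permanent along those rows:
$$Z=\sum_S\operatorname{per}w[H,S]\;\operatorname{per}w[H^c,S^c].$$
Only sets $S$ in the window of the hub contribute, both before and after the step. By Lemma 7, the logarithm of each first factor changes by at most $|H|2^{-d-1}$. The second factors do not change.

The total change in $\ln Z$ is therefore at most $k2^{-d-1}\le\varepsilon$. ∎

### 6.4 Dynamic programming

Apply Theorem 5 with $N=2k+2$. Then $\ell=O(\Lambda)$, $h=O(\Lambda^3)$ and $\gamma^{-1}=O(\Lambda^{21})$. Put
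$$\tau=\lceil\gamma^{-1}\ln(4\nu^3)\rceil,\qquad D=\tau\ell+2=O(\Lambda^{23}).$$

Suppose $i\in B_c$ and $i'\in B_{c'}$ with $c'-c>D$. Fix all other coordinates of a point of $\Omega$. Give coordinate $i$ one of two values $a,a'\in\Omega_i$, and give coordinate $i'$ one of two values $b,b'\in\Omega_{i'}$.

The values $a,a'$ lie in cells at most $c+1$, while $b,b'$ lie in cells greater than $c+1+\tau\ell$. Theorem 5, with $\theta=(1-\gamma)^\tau\le\nu^{-3}/4$, gives
$$|\Phi_{ab}+\Phi_{a'b'}-\Phi_{ab'}-\Phi_{a'b}|\le\ln\frac{1+\theta}{1-\theta}\le\nu^{-3}. \tag{13}$$

For a set $S$ of integers, let $\lambda^S$ agree with $\lambda$ on $\bigcup_{c\in S}B_c$, and equal $\mu_i^+$ in every other coordinate. This point lies in $\Omega$, and $\lambda^\emptyset$ does not depend on $\lambda$. We have
$$\Phi(\lambda)=\Phi(\lambda^\emptyset)+\sum_{c=0}^T\big[\Phi(\lambda^{[0,c]})-\Phi(\lambda^{[0,c-1]})\big].$$

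Replace the $c$th summand by
$$\psi_c(\lambda)=\Phi(\lambda^{[c-D,c]})-\Phi(\lambda^{[c-D,c-1]}).$$
Changing one coordinate at a time writes the difference between the two as a sum of at most $k|B_c|$ expressions of the form (13). Consequently, for all $\lambda\in\Omega$,
$$\Big|\Phi(\lambda)-\Phi(\lambda^\emptyset)-\sum_{c=0}^T\psi_c(\lambda)\Big|\le k^2\nu^{-3}\le\varepsilon. \tag{14}$$

The function $\psi_c$ depends only on the assignments on $B_{c-D},\dots,B_c$. Tabulate it over their candidate sets using Lemma 9. The resulting error in $\sum_c\psi_c$ is at most $2(T+1)\nu^{-3}\le\varepsilon$.

Maximize the tabulated sum over $\mathcal N$ by dynamic programming in $c$, remembering the last $D$ assignments. The total running time is
$$\exp(O(D\Lambda^5))=\exp(O(\Lambda^{28})).$$

The tabulated sum, plus the constant $\Phi(\lambda^\emptyset)$, is within $2\varepsilon$ of $\Phi$ throughout $\mathcal N$. By Lemmas 8 and 10, its maximizer $\lambda$ satisfies
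$$F^*\ge F(\lambda)\ge e^{\Phi(\lambda)}\ge e^{-5\varepsilon}\max_\Omega e^\Phi\ge(1-2\varepsilon)e^{-7\varepsilon}F^*\ge(1-9\varepsilon)F^*.$$

Output the rational vector $\lambda/\|\lambda\|_1$. By (1) and (2), it is a $(1-10\varepsilon)$-approximate PML distribution. The same inequalities show that $e^{\Phi(\lambda)}e^nn^{-n}/(k-m)!$, with the reduced $k$, approximates the optimum to relative error $O(\varepsilon)$, and Lemma 9 evaluates it. This proves Theorem 1. ∎
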